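# The far field of small steady Navier–Stokes flows in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotics of all planar steady Navier–Stokes flows satisfying $|u|\le\varepsilon/|x|$ near infinity or near an isolated singularity. No symmetry is assumed. For a small compactly supported force with zero mean, we give a necessary and sufficient condition for such a flow to exist in $\mathbb R^2$. To leading order it reads $|S|\le\sqrt6\,|M|$, where $S$ is the stresslet and $M$ the torque of the force. When the condition holds, the flow is also the only Leray solution vanishing at infinity.

## 1. Introduction

We study smooth solutions, with single-valued pressure, of
$$-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0 \tag{1}$$
in planar domains. Let $\mathcal F$ be the space of $f\in C_c^\infty(B_1;\mathbb R^2)$ with $\int f=0$, with norm $\|f\|=\|f\|_{C^1}$. Zero mean is necessary for the decay $u=O(1/|x|)$. The *torque* and *stresslet* of $f$ are
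$$M=\int(x_1f_2-x_2f_1),\qquad S=\int(x_1+ix_2)(f_1+if_2).$$
The Stokes flow driven by $f$ is
$$\frac1{4\pi r}\big[\operatorname{Re}(\bar Se^{2i\theta})e_r+Me_\theta\big]+O(r^{-2}).$$
This decay is critical for (1), so the nonlinear term cannot be neglected at infinity.

### Previous results

In three dimensions, flows bounded by $\varepsilon/|x|$ are asymptotic to Landau solutions, both at infinity (Korolev–Šverák [13]) and at a point singularity (Miura–Tsai [15]). The planar problem has remained open.

The planar scale-invariant flows are those of Hamel, and Šverák [18, §5] observed that they do not match the Stokes far field. Guillod and Wittwer [9] classified the flows that are scale-invariant up to rotation, which we call *spirals*. These still have too few parameters. They conjectured that the general far field is described by "a more general family of solutions, yet to be discovered, with one more parameter". Guillod [6] lists the asymptotics at zero net force as an open problem. In the physics literature, Goldshtik, Hussain and Shtern [3] studied bifurcations from source-vortex flows, including a weakly nonlinear analysis and connecting trajectories.

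The best existence results with $O(1/|x|)$ decay require one of the following:

- symmetry, or a finite-codimension condition on $f$ (Yamazaki [20], Guillod [6]);
- a force close to that of a radial rotating flow (Maekawa–Tsurumi [14]);
- large rotation or suction outside a disc (Hillairet–Wittwer [11], Higaki [10], Guo–Hillairet [5]).

Fujii [1, 2] proved ill-posedness and non-uniqueness in critical Besov spaces.

Call $u$ a *Leray solution* if it solves (1) in $\mathbb R^2$, tends to $0$ at infinity, and satisfies $\int|\nabla u|^2\le\int f\cdot u$. Guillod, Korobkov and Ren [8] constructed such solutions for all $f\in\mathcal F$ and asked for decay estimates. Their uniqueness theorem concerns a nonzero velocity at infinity. For uniqueness under symmetry assumptions, see Nakatsuka [16].

### Results

Fix $\eta\in(\frac12,1)$. Smallness constants depend only on $\eta$. Constants in asymptotic statements as $r\to0$ or $r\to\infty$ may also depend on the solution.

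Let $\omega=\partial_1u_2-\partial_2u_1$, and put $U=ru_r$, $V=ru_\theta$, $w=r^2\omega$. Write $\langle\cdot\rangle$ for the mean over $\theta$. Where $f=0$, the quantities
$$\phi=\langle U\rangle,\qquad \mu=\frac{\langle 2V+UV-w\rangle}{2+\phi} \tag{2}$$
are independent of $r$. They encode the flux and the torque. Set
$$\lambda=2+\frac\phi2-\sqrt{4+\frac{\phi^2}4+2i\mu},\qquad \sigma=-\operatorname{Re}\lambda. \tag{3}$$
For small $\phi,\mu$, we have $\sigma>0$ exactly when $\phi(4+\phi)^2<2\mu^2$. Also $\sigma(0,\mu)=\mu^2/16+O(\mu^4)$.

**Theorem 1 (classification).** *For $(\phi,\mu)$ near $0$ there is a number $\rho_*(\phi,\mu)$, equal to $0$ if $\sigma\le0$ and to $(1+o(1))\sqrt{96\sigma}$ if $\sigma>0$. There is also a family $u_{\phi,\mu,a}$, with $a\in\mathbb C$ and $|a|\le\rho_*$, of unforced solutions in $\mathbb R^2\setminus\{0\}$ with invariants $\phi,\mu$. It consists of:*

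- *the source-vortex $u_{\phi,\mu,0}=(\phi e_r+\mu e_\theta)/r$;*
- *for $|a|=\rho_*>0$, spirals: $(U,V)$ is a nonconstant function of $\theta+\tau\log r$ for some $\tau\in\mathbb R$;*
- *for $0<|a|<\rho_*$, connecting flows. These equal a spiral up to $o(1/r)$ as $r\to0$, and satisfy $\max_{|x|=r}|u_{\phi,\mu,a}-u_{\phi,\mu,0}|\asymp r^{-1-\sigma}$ as $r\to\infty$.*

*There is $\varepsilon>0$ such that the following holds for every unforced solution in $\Omega$ with $|u|\le\varepsilon/|x|$ and invariants $\phi,\mu$.*

(i) *If $\Omega=\{|x|>R\}$, then $u=u_{\phi,\mu,a}+O(r^{-1-\eta})$ at infinity, for a unique $a$.*

(ii) *If $\Omega=\mathbb R^2\setminus\{0\}$, then $u=u_{\phi,\mu,a}$ for some $a$.*

(iii) *If $\Omega=\{0<|x|<R\}$, then $u$ equals the source-vortex or a spiral up to $o(1/r)$ as $r\to0$. If $u=o(1/r)$, then either $u=O(r^{\eta-1})$ or*
$$u=\frac{4\sqrt3\,\cos2(\theta-\theta_0)}{r\sqrt{\log(1/r)}}\,e_r+O\Big(\frac1{r\log(1/r)}\Big) \tag{4}$$
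*for some $\theta_0$. Solutions satisfying (4) exist.*

Part (i) is the planar counterpart of the Korolev–Šverák theorem. For small flows it confirms the conjecture of Guillod and Wittwer: the missing parameter is $|a|$.

**Theorem 2 (sharp existence threshold and uniqueness).** *There are $\varepsilon_1>0$ and a continuous function*
$$\mathcal D(f)=|S|-\sqrt6\,|M|+O(\|f\|^2)$$
*on $\{f\in\mathcal F:\|f\|<\varepsilon_1\}$ with the following properties.*

(a) *If $\mathcal D(f)>0$, then (1) has no solution in $\mathbb R^2$ with $|u|\le\varepsilon/|x|$.*

(b) *If $\mathcal D(f)\le0$, there is exactly one such solution, and $|u|\le C\|f\|/(1+|x|)$. If $\mathcal D(f)<0$, then*
$$u=\frac M{4\pi}\frac{x^\perp}{|x|^2}+O(|x|^{-1-\sigma}),\qquad \sigma=\sigma(0,M/4\pi)>0. \tag{5}$$
*If $\mathcal D(f)=0$ and $M\ne0$, the far field is a spiral.*

(c) *If $\mathcal D(f)\le0$, this solution is the only Leray solution.*

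Thus for fixed $f$ and small $t\neq0$, the force $tf$ falls under (b) and (c) if $|S|<\sqrt6|M|$, and under (a) if $|S|>\sqrt6|M|$. Part (c) assumes no smallness or decay rate for the competing solution. It answers the decay question of [8] whenever $\mathcal D(f)\le0$.

Without torque, non-existence holds under a condition at infinity alone.

**Theorem 3.** *Let $f\in\mathcal F$ have $M=0$ and $S\ne0$. For all sufficiently small $t\ne0$, every solution in $\mathbb R^2$ with force $tf$ satisfies $\limsup_{|x|\to\infty}|x||u(x)|\ge\varepsilon$.*

The lower bound is independent of $t$, whereas for the Stokes flow this limit is $O(t)$. We do not treat flows bounded by $C/|x|$ with large $C$. In particular, we do not prove that the slowly decaying wakes seen numerically in [6] appear when $\mathcal D(f)>0$.

### Method

We use the key idea of Pernas-Castaño and Velázquez [17], who studied a thin-film equation on the circle. There, one Fourier harmonic is neutral. Its quadratic self-interaction excites the doubled harmonic, which feeds back at cubic order on a center manifold and produces a $t^{-1/2}$ law.

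We apply this mechanism to (1), with $\log r$ as time, in the manner of Kirchgässner's spatial dynamics [12]. The neutral harmonic is the stresslet. Its cubic feedback turns out to be destabilizing, and it competes with the damping caused by the torque. Theorems 2(c) and 3 concern solutions that need not be small. They require, in addition, a blow-down argument and a winding number argument.

## 2. The equations on the cylinder

Let $H=p+|u|^2/2$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The momentum equation is
$$\nabla H=f+\nabla^\perp\omega-\omega u^\perp. \tag{6}$$
With $s=\log r$ and $h=r^2H$, system (1) becomes
$$\begin{aligned}
U_s&=-V_\theta, & w_s&=2w+h_\theta+Uw-r^3f_\theta,\\
V_s&=U_\theta+w, & h_s&=2h-w_\theta+Vw+r^3f_r .
\end{aligned} \tag{7}$$
Since $\langle UV\rangle_s=\langle Uw\rangle$, we obtain
$$\langle U\rangle_s=0,\qquad \langle2V+UV-w\rangle_s=\langle r^3f_\theta\rangle. \tag{8}$$
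This proves that the quantities (2) are conserved where $f=0$.

Put $P=U+iV$, $Z=h+iw$ and $X=(P,Z)$. We regard $X(s)$ as an element of the real Hilbert space $\mathcal H=H^1(\mathbb T;\mathbb C)^2$. Then
$$X'=AX+N(X)+G, \tag{9}$$
where
$$AX=(iP_\theta+i\operatorname{Im}Z,\ 2Z+iZ_\theta),\quad N(X)=(0,\ i\bar P\operatorname{Im}Z),\quad G=(0,\ r^3(f_r-if_\theta)).$$
The map $N$ is a bounded quadratic map of $\mathcal H$. Solutions of (9) are understood to be continuous in $\mathcal H$ and $C^1$ in $L^2$.

We use standard interior regularity in the following form.

**(R)** Let $q>4$ and let $f$ be smooth. Distributional solutions $u\in L^q_{\rm loc}$ are smooth. If $K=\|u\|_{L^q(B_2)}+\|f\|_{C^1(B_2)}\le K_0$, then $\|u\|_{C^{2,1/2}(B_1)}\le C(K_0,q)K$.

No bound on the pressure is needed. One bootstraps interior $L^p$ estimates in $\Delta^2u=\nabla^\perp\operatorname{curl}(\operatorname{div}(u\otimes u)-f)$.

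Suppose $|u|\le\varepsilon/|x|$ for $\log|x|$ in an interval $I$, with $\varepsilon,\|f\|\le1$. Rescaling (R) and using (6) gives
$$r^2|\nabla u|+r^3|\nabla^2u|+r^3|\nabla H|\le C(\varepsilon+\|f\|)$$
when $s\in I$ is at distance at least $1$ from $\partial I$. Normalize $H$ to vanish at infinity if $\sup I=\infty$, and otherwise at a point of the outermost such circle. For these $s$,
$$\|X(s)\|\le C(\varepsilon+\|f\|). \tag{10}$$
Conversely, by (R), every solution of (9) defines a smooth solution of (1).

Let $J$ be the rotation by $\pi/2$ and $\Sigma=u\otimes u+p\,\mathrm{Id}-\omega J$, so that $\operatorname{div}\Sigma=f$.

**Lemma 4 (removability).** *Let $f$ be smooth in a disc, and let $u$ solve (1) in the punctured disc. Suppose that $\|X(s)\|=O(e^{\eta s})$ as $s\to-\infty$, and that the $r$-independent vector $\oint_{|x|=r}\Sigma n-\int_{B_r}f$ vanishes. Then $u$ extends to a smooth solution across $0$.*

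*Proof.* We have $u=O(r^{\eta-1})$ and $|\omega|+|\Sigma|=O(r^{\eta-2})$. Hence $\operatorname{div}u=0$ and $\operatorname{curl}u=\omega$ hold across $0$ in distributions. For a test field $\varphi$,
$$\oint_{|x|=r}\Sigma n\cdot\varphi=\varphi(0)\cdot\int_{B_r}f+O(r^\eta)\to0 .$$
So $\operatorname{div}\Sigma=f$ also holds across $0$. Since $\eta>\frac12$, we have $u\in L^q_{\rm loc}$ for some $q>4$, and (R) applies. ∎

## 3. The center manifold

### The linear equation

In Fourier coefficients, $X'=AX$ reads
$$P_n'=-nP_n+\tfrac12(Z_n-\overline{Z_{-n}}),\qquad Z_n'=(2-n)Z_n .$$
Define
$$Q_n=P_n-\frac{Z_n}4+\frac{\overline{Z_{-n}}}{4(n+1)}\quad(n\ne-1),\qquad Q_{-1}=P_{-1}-\frac{Z_{-1}}4 .$$
The map $(P,Z)\mapsto(Q,Z)$ is an isomorphism both in $H^1$ and in $L^2$. In these coordinates,
$$Q_n'=-nQ_n\quad(n\neq-1),\qquad Q_{-1}'=Q_{-1}-\tfrac12\overline{Z_1}.$$
Thus $A$ is diagonal with integer eigenvalues, except for a Jordan coupling of length two at the eigenvalue $1$.

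The kernel of $A$ has coordinates
$$b=Q_0=\langle P\rangle-\tfrac i2\langle w\rangle,\qquad a=\tfrac12Z_2,$$
and its spectral projection is
$$\Pi X=\big(b+\operatorname{Re}(ae^{2i\theta}),\ 2ae^{2i\theta}\big). \tag{11}$$

Let $\Pi_\pm$ be the projections onto the positive and negative spectrum. Put $\mathcal K(s)=e^{sA}\Pi_-$ for $s>0$ and $\mathcal K(s)=-e^{sA}\Pi_+$ for $s<0$. The formulas above give
$$\|\mathcal K(s)\|_{\mathcal H\to\mathcal H}\le C(1+|s|)e^{-|s|}. \tag{12}$$

Let $\mathcal B_\gamma$ be the space of continuous $Y:\mathbb R\to\mathcal H$ with $\|Y\|_\gamma=\sup_s e^{-\gamma s}\|Y(s)\|<\infty$. For $0<\gamma<1$, the operator
$$T_\pm g(s)=\int_{\mp\infty}^s\Pi g+(\mathcal K*g)(s)$$
is bounded on $\mathcal B_{\pm\gamma}$. It gives the unique solution of $Y'=AY+g$ in that space. Uniqueness holds mode by mode, because $\gamma$ is not an integer.

### The nonlinear equation

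Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set $N_\delta(X)=\chi(\|X\|^2/\delta^2)N(X)$. This map is smooth, has bounded derivatives, and satisfies
$$\|DN_\delta(X)\|\le C\min(\|X\|,\delta),\qquad \|D^2N_\delta(X)\|\le C. \tag{13}$$

We apply the center manifold theorem of Vanderbauwhede and Iooss [19, Theorems 1 and 2]. It requires a finite-dimensional center space, and unique bounded solvability of the complementary linear equation in the spaces of functions of growth $e^{\gamma|s|}$, $0\le\gamma<1$. These properties follow from (11), (12) and the diagonalization.

For small $\delta$, the theorem provides a $C^5$ map $\Psi:\Pi\mathcal H\to(1-\Pi)\mathcal H$ with $\Psi(0)=0$ and $D\Psi(0)=0$. Its graph $\mathcal M$ is exactly the union of the trajectories of all solutions of
$$X'=AX+N_\delta(X),\qquad s\in\mathbb R,\qquad \|X(s)\|=O(e^{\eta|s|}).$$
We call these solutions *center orbits*. We fix $\delta$ so small that, in addition, $\operatorname{Lip}(N_\delta)\|T_\pm\|\le\frac12$ on $\mathcal B_{\pm\eta}$ and on $\mathcal B_{\pm\eta/2}$.

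**Lemma 5 (tracking).** *Suppose $X'=AX+N_\delta(X)+g$ on $\mathbb R$, with $\|X(s)\|=O(e^{\eta|s|})$ and $g\in\mathcal B_{\pm\eta}$. Then $X=X^c+Y$, where $X^c$ is a center orbit and $\|Y\|_{\pm\eta}\le C\|g\|_{\pm\eta}$.*

*Proof.* Solve
$$Y=T_\pm\big(N_\delta(X)-N_\delta(X-Y)+g\big) \tag{14}$$
by contraction in $\mathcal B_{\pm\eta}$. Then $X-Y$ solves the unforced truncated equation and has the required growth. ∎

We have $\phi+i\mu=b+O(\|X\|^2)$. Hence $(\phi,\mu,a)$ are $C^5$ coordinates on $\mathcal M$ near $0$. Denote the corresponding point by $\Gamma(\phi,\mu,a)$. We keep the chart inside $\{\|X\|<\delta\}$, where $N_\delta=N$ and $\phi,\mu$ are conserved.

The equilibria $(\phi+i\mu,0)$ lie on $\mathcal M$, so they equal $\Gamma(\phi,\mu,0)$. By (11),
$$\Gamma(\phi,\mu,a)=\big(\phi+i\mu+\operatorname{Re}(ae^{2i\theta}),\ 2ae^{2i\theta}\big)+O\big(|a|(|\phi|+|\mu|+|a|)\big). \tag{15}$$

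**Proposition 6 (amplitude equation).** *In this chart the flow is $\phi'=\mu'=0$ and*
$$a'=\lambda(\phi,\mu)\,a+\kappa(\phi,\mu,|a|)\,|a|^2a. \tag{16}$$
*Here $\lambda$ is given by (3). The function $\kappa$ is $C^2$, even in its last argument and real for $\mu=0$, and $\kappa(0,0,0)=\frac1{96}$.*

*Proof.* By (9), $a'=F(\phi,\mu,a)$, where $F=\frac i2\langle\bar Pwe^{-2i\theta}\rangle$ is evaluated at $\Gamma$. Invariance of $\mathcal M$ gives
$$D_a\Gamma\,[F]=A\Gamma+N(\Gamma). \tag{17}$$

*Symmetry.* The truncated equation commutes with shifts of $\theta$ and with the reflection $X(\theta)\mapsto\overline{X(-\theta)}$. So $\mathcal M$ is invariant under both. In particular,
$$\Gamma(\phi,\mu,e^{2i\alpha}a)(\theta)=\Gamma(\phi,\mu,a)(\theta+\alpha). \tag{18}$$
Likewise $F(\phi,\mu,e^{i\alpha}a)=e^{i\alpha}F(\phi,\mu,a)$ and $F(\phi,-\mu,\bar a)=\overline{F(\phi,\mu,a)}$. Apply Taylor's formula to the odd function $\rho\mapsto F(\phi,\mu,\rho)$ of a real variable. This gives (16), with the stated regularity and symmetry of $\kappa$, for some continuous $\lambda$ with $\lambda(0,0)=0$.

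*The linear coefficient.* Differentiating (17) at $a=0$ shows that $D_a\Gamma(\phi,\mu,0)[e^{\lambda s}]$ solves the linearization of (7) at $(\phi+i\mu,0)$. By (15) and (18), its $w$-component is $\operatorname{Im}(c\,e^{\lambda s+2i\theta})$ with $c$ close to $2$. Eliminating $h$ from the linearized system gives
$$(\partial_s-2)(\partial_s-2-\phi)w=-w_{\theta\theta}+\mu w_\theta .$$
Hence $(\lambda-2)(\lambda-2-\phi)=4+2i\mu$. The root vanishing at the origin is (3).

*The cubic coefficient.* For real $\rho$, expand $\Gamma(0,0,\rho)=\rho X^{(1)}+\rho^2X^{(2)}+O(\rho^3)$. By (15),
$$P^{(1)}=\cos2\theta,\qquad w^{(1)}=2\sin2\theta .$$
Since $F(0,0,\rho)=O(\rho^3)$, equation (17) gives $AX^{(2)}=-(0,i\sin4\theta)$. The conditions $a=\rho$ and $\phi=\mu=0$, together with $V^{(1)}=0$, give $\Pi X^{(2)}=0$. Therefore
$$Z^{(2)}=\tfrac14e^{4i\theta}+\tfrac1{12}e^{-4i\theta},\qquad w^{(2)}=\tfrac16\sin4\theta,\qquad P^{(2)}=\tfrac1{24}\cos4\theta .$$
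The coefficient of $\rho^3$ in $\bar Pw$ is
$$\tfrac16\cos2\theta\sin4\theta+\tfrac1{12}\cos4\theta\sin2\theta=\tfrac1{24}\sin2\theta+\tfrac18\sin6\theta .$$
Thus $\kappa(0,0,0)=\frac i2\cdot\frac1{24}\cdot\frac1{2i}=\frac1{96}$. ∎

## 4. Proof of Theorem 1

### The reduced dynamics

For $\rho=|a|$, equation (16) gives
$$\rho'=\rho\,\nu(\rho),\qquad \nu(\rho)=-\sigma+\rho^2\operatorname{Re}\kappa(\phi,\mu,\rho).$$
Restrict the chart to $|a|\le d_0$ and $|\phi|,|\mu|\le d_1$, with $d_1\ll d_0\ll1$. We can arrange that
$$\partial_\rho\nu\ge\rho/96,\qquad \nu(d_0)>0,\qquad \|D_aF\|\le\eta/2 .$$

If $\sigma>0$, let $\rho_*$ be the unique zero of $\nu$ in $(0,d_0)$. Otherwise let $\rho_*=0$. Then $\rho_*$ is continuous, and $\rho_*^2=\sigma/\operatorname{Re}\kappa(\phi,\mu,\rho_*)$ when $\sigma>0$. In particular,
$$\rho_*(0,\mu)=\sqrt6\,|\mu|+O(\mu^2). \tag{19}$$
This agrees with the small-amplitude expansion of the explicit spirals in [9, §4].

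The orbits in the chart behave as follows.

1. If $|a|>\rho_*$, then $\nu$ is positive and increases along the orbit. The orbit leaves the chart in finite forward time.
2. If $|a|\le\rho_*$, this inequality persists for all $s\in\mathbb R$.
3. If $|a|=\rho_*>0$, then $a(s)=a(0)e^{2i\tau s}$ for some real $\tau$. By (15) and (18), the flow is a spiral.
4. If $0<|a|<\rho_*$, then $\rho\to0$ exponentially as $s\to\infty$. So $\rho^2$ is integrable at $+\infty$, and $\rho\asymp e^{-\sigma s}$.
5. Every orbit stays in the chart as $s\to-\infty$. If $\sigma\le0$, it tends to $a=0$. If $\sigma>0$ and $a\ne0$, then $\rho\to\rho_*$ exponentially, because $\partial_\rho\nu(\rho_*)>0$. In that case $(\arg a)'-2\tau$ is integrable at $-\infty$, so the orbit converges to a spiral orbit.

For $|a|\le\rho_*$, define $u_{\phi,\mu,a}$ to be the flow with $X(0)=\Gamma(\phi,\mu,a)$. Its stated properties follow from items 2–5 and (15).

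Choose $\varepsilon$ so small that all points of $\mathcal M$ of norm at most $C\varepsilon$ lie in the interior of the chart, and $C\varepsilon<\delta$. Here $C$ ranges over the finitely many constants that occur below.

### Part (i)

After rescaling, (10) holds for $s\ge0$. Let $\zeta$ be a smooth cutoff with values in $[0,1]$, equal to $0$ for $s\le0$ and $1$ for $s\ge1$. Then $\zeta X$ satisfies the hypotheses of Lemma 5 with
$$g=\zeta'X+\zeta N(X)-N(\zeta X),$$
which is supported in $[0,1]$ and has norm at most $C\varepsilon$. Hence
$$\|X(s)-X^c(s)\|\le C\varepsilon e^{-\eta s}\qquad(s\ge1). \tag{20}$$
The center orbit $X^c$ therefore stays in the chart for $s\ge1$. Letting $s\to\infty$ shows that it has the same invariants as $X$. By item 1, $|a|\le\rho_*$. The family $u_{\phi,\mu,a}$ is invariant under rescaling, so the expansion follows.

Since $\|D_aF\|\le\eta/2$, two distinct solutions of (16) with $|a|\le\rho_*$ stay at distance at least $ce^{-\eta s/2}$ for $s\ge0$. By (11), the $P$-component of $\Gamma$ is bi-Lipschitz in $a$ on a small chart. Thus $a$ is unique.

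### Part (ii)

By (10), $X$ is itself a center orbit, and it stays in the chart. Apply item 1.

### Part (iii)

The argument for (i), with $T_+$ in place of $T_-$, gives $X=X^c+O(e^{\eta s})$ as $s\to-\infty$, with $X^c$ in the chart. Item 5 gives the first assertion.

If $u=o(1/r)$, then $w\to0$ by (R), so $\phi=\mu=0$. If $X^c=0$, then $u=O(r^{\eta-1})$. Otherwise $\arg a$ is constant, because $\kappa$ is real, and
$$(\rho^{-2})'=-\tfrac1{48}+O(\rho^2).$$
Hence $\rho^{-2}=|s|/48+O(\log|s|)$ as $s\to-\infty$, and (15) gives (4). Every backward orbit in the chart with $\phi=\mu=0$ and $a\ne0$ yields such a solution. ∎

## 5. Proof of Theorem 2(a) and (b)

### Definition of $\mathcal D$

The forcing $G$ vanishes for $s\ge0$ and satisfies $\|G(s)\|\le C\|f\|e^{3s}$. By contraction, the equation
$$X^f=T_+\big(N_\delta(X^f)+G\big)$$
has a unique solution in $\mathcal B_\eta$. Apply Lemma 5 with $T_-$ to write $X^f=X^c+Y^f$. Both Picard iterations, started at $0$, also converge with $\eta/2$ in place of $\eta$. Thus
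$$\|X^f\|_\eta+\|X^f\|_{\eta/2}+\|Y^f\|_{-\eta}+\|Y^f\|_{-\eta/2}\le C\|f\| . \tag{21}$$

For small $f$, write $X^c(0)=\Gamma(\phi_f,\mu_f,a_f)$. The mean $\langle U\rangle$ is conserved even by the truncated equation. It vanishes for $X^f$, and $Y^f\to0$ as $s\to\infty$. So $\phi_f=0$. Define
$$\mathcal D(f)=4\pi\big(|a_f|-\rho_*(0,\mu_f)\big).$$

The definitions of $T_\pm$ give
$$\Pi X^c(0)=\int_{-\infty}^0\Pi G+\int_{-\infty}^0\Pi N_\delta(X^f)+\int_0^\infty\Pi\big[N_\delta(X^f)-N_\delta(X^f-Y^f)\big].$$
By (13) and (21), the last two integrands are bounded by $C\|f\|^2e^{-\eta|s|/2}$. For the first integral, use $dx=r^2\,ds\,d\theta$ and $f_r-if_\theta=e^{i\theta}(f_1-if_2)$. Its coordinates are $b=iM/4\pi$ and $a=\bar S/4\pi$. Therefore
$$\mu_f=\frac M{4\pi}+O(\|f\|^2),\qquad a_f=\frac{\bar S}{4\pi}+O(\|f\|^2). \tag{22}$$
Together with (19), this gives the expansion of $\mathcal D$.

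For continuity, the contraction estimate gives $\|X^f-X^{\tilde f}\|_{\eta/2}\le C\|f-\tilde f\|$. Subtracting the two equations (14) and using (13), we get
$$\|Y^f-Y^{\tilde f}\|_{-\eta/2}\le C\|f-\tilde f\|+C\|Y^f\|_{-\eta}\|X^f-X^{\tilde f}\|_{\eta/2}.$$
So $X^c(0)$, and hence $\mathcal D$, depends continuously on $f$.

### Necessity and uniqueness

Take $\varepsilon_1\le\varepsilon$. Let $u$ solve (1) in $\mathbb R^2$ with $|u|\le\varepsilon/|x|$. By (10), $\|X(s)\|\le C\varepsilon<\delta$ for all $s$. Smoothness at the origin gives $X=O(e^s)$ as $s\to-\infty$. Hence $X\in\mathcal B_\eta$, and $X=X^f$. This proves uniqueness.

Moreover, $X^c=X-Y^f$ stays in the chart for $s\ge0$. By item 1 of Section 4, $\mathcal D(f)\le0$. This proves (a).

### Existence and far field

Suppose $\mathcal D(f)\le0$. By item 2, (19) and (22), we have $\|X^c(s)\|\le C\|f\|$ for all $s$. With (21), this gives
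$$\|X^f(s)\|\le C\|f\|\min(1,e^{\eta s}). \tag{23}$$
For small $\varepsilon_1$ the cutoff is inactive, so $X^f$ defines a solution $u$ in $\mathbb R^2\setminus\{0\}$ with $|u|\le\varepsilon/|x|$.

Since $\Sigma=O(r^{-2})$ at infinity and $\int f=0$, the constant vector in Lemma 4 is zero. Hence $u$ is smooth in $\mathbb R^2$. By (23) and (R), $|u|\le C\|f\|/(1+|x|)$.

Integrating (8) shows that $u$ has $\mu=M/4\pi$ for $r\ge1$. Since $Y^f\to0$, we get $\mu_f=M/4\pi$. Finally, (21) gives
$$u=u_{0,\,M/4\pi,\,a_f}+O(r^{-1-\eta}).$$
The far-field statements now follow from Theorem 1. ∎

If $\mathcal D(f)<0$ and $a_f\ne0$, the exponent in (5) is exact. By (22), this applies to $tf$ for small $t\ne0$ whenever $0<|S|<\sqrt6|M|$.

## 6. Proof of Theorem 2(c)

Let $\langle u\rangle_r$ denote the mean of the Cartesian vector $u$ over $|x|=r$. We use the "first basic estimate" of Guillod, Korobkov and Ren [8, §3], which builds on Gilbarg–Weinberger [4]. It states that an unforced solution in $r_1\le|x|\le r_2$ satisfies
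$$|\langle u\rangle_{r_1}-\langle u\rangle_{r_2}|\le C\Big(1+\frac1{r_1m}\Big)\|\nabla u\|_{L^2(r_1<|x|<r_2)},\qquad m=\max_{j=1,2}|\langle u\rangle_{r_j}|,$$
with an absolute constant $C$. If $u$ is unforced in $|x|\ge1$ and tends to $0$ at infinity, letting $r_2\to\infty$ gives
$$|\langle u\rangle_1|^2\le C\big(1+|\langle u\rangle_1|\big)\|\nabla u\|_{L^2(|x|>1)}. \tag{24}$$

Define the energy flux $\mathcal E_u(r)=\oint_{|x|=r}(Hu_r-u\cdot\partial_ru)$. Every smooth solution in $\mathbb R^2$ satisfies
$$\int_{B_r}|\nabla u|^2=\int_{B_r}f\cdot u-\mathcal E_u(r). \tag{25}$$
If $|u|\le\varepsilon/|x|$ near infinity, then $\mathcal E_u(r)\to0$ by the estimates of Section 2, so $u$ is a Leray solution. This applies to the solution of Section 5.

For any Leray solution, subtracting (25) from the energy inequality gives
$$\int_{|x|>r}|\nabla u|^2\le\mathcal E_u(r)\qquad\text{whenever }\operatorname{supp}f\subset B_r . \tag{26}$$

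**Lemma 7.** *Let $u_k$ be Leray solutions with forces $f_k\to0$ in $\mathcal F$. Then $\|\nabla u_k\|_{L^2}\le C\|f_k\|$, and $u_k\to0$ in $C^2_{\rm loc}(\mathbb R^2)$.*

*Proof.* The first claim follows from the energy inequality, $\int f_k=0$ and the Poincaré inequality. By (24), $\langle u_k\rangle_1\to0$. So $u_k\to0$ in $H^1_{\rm loc}$, and hence in $L^q_{\rm loc}$ for all $q<\infty$. Apply (R). ∎

By part (b), it suffices to prove the following: for small $\varepsilon_1$, every Leray solution with $\mathcal D(f)\le0$ satisfies $|x||u|\le\varepsilon$.

Suppose not. Then there are counterexamples $u_k$ with $f_k\to0$ and $\mathcal D(f_k)\le0$. Let $R_k=e^{s_k}$ be the smallest radius $r$ at which $\max_{|x|=r}|x||u_k|=\varepsilon$. By Lemma 7, $R_k\to\infty$.

**Step 1: comparison inside $B_{R_k}$.** Normalize the pressure as in (10), so that $\|X_k(s)\|\le C\varepsilon$ for $s\le s_k-1$. Put $Y_k=X_k-X^{f_k}$. Let $\zeta$ be a cutoff equal to $1$ for $s\le s_k-2$ and $0$ for $s\ge s_k-1$. Then $\zeta Y_k\in\mathcal B_\eta$, and
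$$\zeta Y_k=T_+\Big(\zeta\big[N_\delta(X_k)-N_\delta(X^{f_k})\big]+\zeta'Y_k\Big).$$
Absorbing the first term gives $\|\zeta Y_k\|_\eta\le C\varepsilon e^{-\eta s_k}$. Since $\mathcal D(f_k)\le0$, estimate (23) applies to $X^{f_k}$. Therefore
$$\|X_k(s_k+s)\|\le C\|f_k\|+C\varepsilon e^{\eta s}\qquad(s\le-1). \tag{27}$$

**Step 2: blow-down.** Set $v_k(x)=R_ku_k(R_kx)$ and $r_0=\frac1{10}$. Each $v_k$ is a Leray solution whose force has zero mean and is supported in $B_{1/R_k}$. We have $|v_k|\le\varepsilon/|x|$ in $B_1$, and $\max_{|x|=1}|v_k|=\varepsilon$.

The fluxes $\mathcal E_{v_k}(r_0)$ are bounded. By (26), $\nabla v_k$ is bounded in $L^2(|x|>r_0)$. Hence $v_k$ is bounded in $L^q_{\rm loc}(\mathbb R^2\setminus\{0\})$ for all $q<\infty$. By (R), a subsequence converges in $C^2_{\rm loc}(\mathbb R^2\setminus\{0\})$ to an unforced solution $v$. By (6) and (27), the pressures converge as well along a further subsequence.

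By (27), the limit satisfies $\|X(s)\|\le C\varepsilon e^{\eta s}$ for $s\le-1$. Also $\oint_{|x|=r_0}\Sigma n=0$ for each $v_k$, and so for $v$. By Lemma 4, $v$ is a smooth unforced solution in all of $\mathbb R^2$.

**Step 3: contradiction.** By (26) for $v_k$ and (25) for $v$,
$$\limsup_k\int_{|x|>r_0}|\nabla v_k|^2\le\mathcal E_v(r_0)=-\int_{B_{r_0}}|\nabla v|^2\le0 .$$
So $v$ is constant in $|x|>r_0$, and its modulus is $\varepsilon$. But (24), applied to $v_k$, now gives $\langle v_k\rangle_1\to0$. This contradiction completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 3

Suppose there are nonzero $t_k\to0$ and solutions $u_k$ with force $t_kf$ and $\limsup_{|x|\to\infty}|x||u_k|<\varepsilon$. We count the zeros of the vorticity on a large circle in two ways.

**Four zeros, from the near field.** By the remark after (25), each $u_k$ is a Leray solution. By Lemma 7, $\omega_k/t_k$ is bounded in $L^2(\mathbb R^2)$ and $u_k\to0$ in $C^2_{\rm loc}$. Moreover,
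$$(-\Delta+u_k\cdot\nabla)(\omega_k/t_k)=\operatorname{curl}f .$$
By interior estimates, $\omega_k/t_k$ converges in $C^1_{\rm loc}$ to the unique $L^2$ solution $\omega_0$ of $-\Delta\omega_0=\operatorname{curl}f$.

Expanding the logarithmic potential and using $\int f=0$ gives
$$\omega_0=\frac{\operatorname{Im}(\bar Se^{2i\theta})}{2\pi r^2}+O(r^{-3}),$$
and this expansion may be differentiated in $\theta$. Since $S\ne0$, there is $R>1$ such that $\omega_0$ has exactly four zeros, all simple, on each circle $|x|=r$ with $R\le r\le2R$. The same then holds for $\omega_k$ when $k$ is large. Fix such a $k$ and drop the index.

**Six zeros, from the far field.** Since $M=0$, (8) gives $\phi=\mu=0$ for $r\ge1$. As $\rho_*(0,0)=0$, the center orbit in (20) is zero. With $H$ normalized to vanish at infinity, we therefore have $\|X(s)\|=O(e^{-\eta s})$ as $s\to\infty$.

Put $W=H+i\omega=e^{-2s}Z$. For $s>0$, equation (9) gives
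$$(\partial_s-i\partial_\theta)W=i\bar P\operatorname{Im}W .$$
In the variable $y=e^{-s+i\theta}$, we have $\partial_s-i\partial_\theta=-2\bar y\,\partial_{\bar y}$. So in $0<|y|<1/R$,
$$\partial_{\bar y}W=qW,\qquad |q|\le\frac{|P|}{2|y|}\le C|y|^{\eta-1},\qquad W=O(|y|^{2+\eta}),$$
where we set $q=0$ at the zeros of $W$.

We now use the similarity principle of Bers and Vekua. Extend $q$ by zero. Then $q\in L^4$, so its Cauchy transform $\beta$ is continuous, lies in $W^{1,4}_{\rm loc}$, and satisfies $\partial_{\bar y}\beta=q$. The function $e^{-\beta}W$ is holomorphic in the punctured disc, is not identically zero, and is $O(|y|^{2+\eta})$. It therefore extends holomorphically, with a zero of order at least $3$ at $y=0$.

Choose $r\in(R,2R)$ such that $W\ne0$ on $|y|=1/r$. By the argument principle, $W$ winds at least three times around $0$ along this circle. Hence $\omega=\operatorname{Im}W$ has at least six zeros on $|x|=r$. This contradicts the first count. ∎

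## References

[1] M. Fujii, Ill-posedness of the two-dimensional stationary Navier–Stokes equations on the whole plane, *Ann. PDE* 10 (2024).

[2] M. Fujii, Non-unique $L^2$ solutions to the stationary Navier–Stokes equations on the whole plane, arXiv:2608.17456.

[3] M. Goldshtik, F. Hussain, V. Shtern, Symmetry breaking in vortex-source and Jeffery–Hamel flows, *J. Fluid Mech.* 232 (1991).

[4] D. Gilbarg, H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier–Stokes equations with bounded Dirichlet integral, *Ann. Scuola Norm. Sup. Pisa* 5 (1978).

[5] Z. Guo, M. Hillairet, Extension of Hamel paradox for the 2D exterior Navier–Stokes problem, arXiv:2412.17399.

[6] J. Guillod, *Steady solutions of the Navier–Stokes equations in the plane*, arXiv:1511.03938. For the wake asymptotics, see also [7].

[7] J. Guillod, P. Wittwer, Asymptotic behaviour of solutions to the stationary Navier–Stokes equations in two dimensional exterior domains with zero velocity at infinity, arXiv:1307.6807.

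[8] J. Guillod, M. Korobkov, X. Ren, Existence and uniqueness for plane stationary Navier–Stokes flows with compactly supported force, *Comm. Math. Phys.* 397 (2023); arXiv:2111.11042.

[9] J. Guillod, P. Wittwer, Generalized scale-invariant solutions to the two-dimensional stationary Navier–Stokes equations, *SIAM J. Math. Anal.* 47 (2015); arXiv:1403.7330.

[10] M. Higaki, Existence of planar non-symmetric stationary flows with large flux in an exterior disk, arXiv:2207.11922.

[11] M. Hillairet, P. Wittwer, On the existence of solutions to the planar exterior Navier–Stokes system, *J. Differential Equations* 255 (2013).

[12] K. Kirchgässner, Wave-solutions of reversible systems and applications, *J. Differential Equations* 45 (1982).

[13] A. Korolev, V. Šverák, On the large-distance asymptotics of steady state solutions of the Navier–Stokes equations in 3D exterior domains, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 28 (2011).

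[14] Y. Maekawa, H. Tsurumi, Existence of the stationary Navier–Stokes flow in $\mathbb R^2$ around a radial flow, *J. Differential Equations* 350 (2023); arXiv:2111.12432.

[15] H. Miura, T.-P. Tsai, Point singularities of 3D stationary Navier–Stokes flows, *J. Math. Fluid Mech.* 14 (2012).

[16] T. Nakatsuka, On uniqueness of symmetric Navier–Stokes flows around a body in the plane, *Adv. Differential Equations* 20 (2015).

[17] T. Pernas-Castaño, J. J. L. Velázquez, Analysis of a thin film approximation for two-fluid Taylor–Couette flows, arXiv:1905.13606.

[18] V. Šverák, On Landau's solutions of the Navier–Stokes equations, *J. Math. Sci.* 179 (2011).

[19] A. Vanderbauwhede, G. Iooss, Center manifold theory in infinite dimensions, *Dynamics Reported (N.S.)* 1 (1992), 125–163.

[20] M. Yamazaki, The stationary Navier–Stokes equation on the whole plane with external force with antisymmetry, *Ann. Univ. Ferrara* 55 (2009).
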